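\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\T{\mathbb T}
\newcommand\E{\mathbb E}
\renewcommand\P{\mathbb P}
\renewcommand\L{\mathrm L}
\renewcommand\H{\mathrm H}
\newcommand\e{\mathrm e}
\newcommand\di{\,\mathrm d}
\newcommand\eps{\varepsilon}
\newcommand\vrho{\varrho}
\newcommand\vphi{\varphi}
\newcommand\La{\Lambda}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cC{\mathcal C}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cV{\mathcal V}
\newcommand\cZ{\mathcal Z}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\tn}[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert}
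\newcommand{\scal}[1]{\langle #1\rangle}
\newcommand\beq{\begin{equation}}
\newcommand\eeq{\end{equation}}

\begin{document}

\title[Exponential dynamical localization for Poisson potentials]
{Exponential dynamical localization and the Wegner estimate for
Schr\"odinger operators with Poisson random potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In dimension two and higher, we prove that the Schr\"odinger operator with a
nonnegative Poisson random potential has exponential dynamical localization
in expectation at the bottom of the spectrum. In the same region we obtain a
Wegner estimate that is linear in the volume and in the length of the energy
interval, so the integrated density of states is Lipschitz continuous there.
At high density both results hold in any prescribed energy interval. No
smoothness or symmetry of the single-site potential is assumed.
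\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Background and motivation}

The basic model of a quantum particle in an amorphous solid places one copy of
a fixed potential $u$ at each point of a random set $X\subset\R^d$:
\beq\label{H}
H=-\Delta+V\quad\text{on }\L^2(\R^d),\qquad
V=\sum_{\zeta\in X}u_\zeta,\qquad u_\zeta=u(\cdot-\zeta).
\eeq
When $X$ is a homogeneous Poisson process of density $\vrho>0$, this is the
\emph{Poisson Hamiltonian}. There are no random coupling constants. All the
randomness lies in the number and the positions of the impurities.

For $u\ge0$, Lifshitz tails go back to \cite{DV}, and Stolz \cite{Sto} proved
localization in one dimension. In higher dimensions, almost sure exponential
and dynamical localization at the bottom of the spectrum is a theorem of
Germinet, Hislop and Klein \cite{GHK}. They adapted the multiscale analysis
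that Bourgain and Kenig \cite{BK} had devised for Bernoulli couplings. This
analysis uses only the presence or absence of impurities, and it bounds the
probability of a resonance in a box of side $L$ by $L^{-pd}$ with $p<\frac38$.

Germinet and Klein \cite{GK2} worked out the consequences of such a bound.
Their results, which they note are also valid for Poisson Hamiltonians, are to
our knowledge the strongest available. In an interval $I$ at the bottom of the
spectrum, the integrated density of states is log-H\"older continuous of any
order less than $\frac{3d}8$, eigenfunction correlations decay almost surely
like a stretched exponential, and
\beq\label{old}
\E\Big\{\sup_t\big\|\scal x^{qd}\e^{-itH}\chi_I(H)\chi_{[0,1]^d}\big\|_1^s\Big\}
<\infty\quad\text{for}\quad q>0,\ \ 0<s<\frac{3}{8q+4}.
\eeq
Since $s<1$, this does not bound the expectation of any moment of the position.

Much more is known for Anderson Hamiltonians whose coupling constants have a
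bounded density. They satisfy a Wegner estimate that is linear in volume and
energy \cite{CHK}, and at the bottom of the spectrum their eigenfunction
correlator decays exponentially in expectation \cite{AENSS}. The proofs rest on
monotonicity in the couplings. Moving an impurity is not a monotone operation.
For the random displacement model a substitute was found in \cite{KLNS}, but it
relies on reflection symmetry and on the underlying lattice.

In this article we use the positions of the impurities to obtain both of these
conclusions for the Poisson Hamiltonian, in every dimension $d\ge2$ and for all
the single-site potentials allowed in \cite{GHK}.

\subsection{Main results}

Let $\La_L(x)$ be the box of side $L$ centered at $x$, let $\La_L=\La_L(0)$,
and let $\chi_x$ be the characteristic function of $\La_1(x)$. Throughout,
$d\ge2$ and $u$ is a measurable function with
\beq\label{u}
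u_-\chi_{\La_{\delta_-}}\le u\le u_+\chi_{\La_1}
\quad\text{for some }u_\pm,\delta_->0 .
\eeq
Up to the choice of the unit of length, this is the hypothesis of \cite{GHK}.
We set $P(B)=\chi_B(H)$, and we write $\norm\cdot_1$ and $\norm\cdot_2$ for the
trace and Hilbert--Schmidt norms. The integrated density of states is
$N(E)=\E\tr\chi_0P(]-\infty,E])\chi_0$. For odd $L\ge3$, $H_L$ is the operator
\eqref{H} on the torus $\T_L=\R^d/L\Z^d$, with impurities at $X\cap\La_L$.

The first theorem concerns an arbitrary fixed density.

\begin{theorem}\label{thm1}
Let $H$ be a Poisson Hamiltonian with density $\vrho>0$ in dimension $d\ge2$.
There exist $E_0>0$, $\nu>0$ and $C<\infty$ such that the following holds with
$I=[0,E_0]$.

\emph{(i)} For all $x,y\in\Z^d$,
\begin{gather}
\E\Big\{\sup_{|f|\le1}\norm{\chi_xf(H)P(I)\chi_y}_1\Big\}\le C\e^{-\nu|x-y|},
\label{EDL}\\
\E\Big\{\sum_{E\in I}\norm{\chi_xP(\{E\})}_2\norm{\chi_yP(\{E\})}_2\Big\}
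\le C\e^{-\nu|x-y|},\label{corr}
\end{gather}
where the supremum is over Borel functions.

\emph{(ii)} For all $E\in I$, odd $L\ge3$ and $\e^{-L}\le\delta\le1$,
\beq\label{wegner}
\E\big\{\tr\chi_{[E-\delta,E+\delta]}(H_L)\big\}\le C\delta L^d .
\eeq
In particular, $N$ is Lipschitz continuous on $I$.
\end{theorem}

The second theorem concerns an arbitrary fixed interval.

\begin{theorem}\label{thm2}
Let $d\ge2$ and $E_0>0$. There is $\vrho_0$ such that for each
$\vrho\ge\vrho_0$ the conclusions of Theorem~\ref{thm1} hold on $[0,E_0]$, with
$\nu$ and $C$ depending on $\vrho$.
\end{theorem}

By the RAGE theorem, \eqref{EDL} implies that the spectrum in $I$ is almost
surely pure point. By \eqref{corr}, the eigenvalues have finite multiplicity
and the eigenfunctions decay exponentially. In place of \eqref{old} we get
\[
\E\Big\{\sup_t\big\|\e^{\nu|x|/4}\e^{-itH}P(I)\chi_0\big\|_2^2\Big\}<\infty .
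\]
Some lower bound on $\delta$ is necessary in \eqref{wegner}, because the torus
is empty with positive probability. We do not treat $d=1$, sign-changing $u$,
or energies outside the region of localization, and we do not prove that the
eigenvalues are simple.

Our substitute for monotonicity is the \emph{force}
\beq\label{force}
F_\psi(y)=\nabla g_\psi(y)=\int u_y\nabla(\psi^2),\qquad
\text{where}\quad g_\psi(y)=\int u_y\psi^2 .
\eeq
If $\psi$ is a normalized real eigenfunction with a simple eigenvalue, then
$F_\psi(\zeta)$ is the gradient of that eigenvalue with respect to the position
of the impurity $\zeta$. A convexity argument bounds the expected sum of the
squared forces, over the eigenvalues in an interval, by a multiple of its
length. This idea is due to Erd\H os and Hasler \cite{EH}, who used it for
random magnetic fields together with a deterministic lower bound on the
gradient. No such bound exists here: the ground state of a lattice of
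impurities exerts no force on any of them.

The main step, Proposition~\ref{propF}, is therefore a probabilistic lower
bound on the forces. Where the potential is high, $g_\psi$ is strictly
subharmonic, so its gradient can be small only on a porous set. The difficulty
is that $\psi$ changes when the impurities move. We show that it changes little
once a sparse family of its local averages is prescribed, and that the entropy
of these averages is smaller than the gain from porosity. Counting the
parameters of a solution space plays a related role in \cite{BKl,DS}. The
sparseness comes from the multiscale analysis of \cite{GHK}, which we use as an
input.

This argument needs many impurities at which $\psi$ is not too small. At the
level of probability that we require, $V$ has very large local peaks, and the
unique continuation principle of \cite{BK}, which depends on $\norm V_\infty$,
is too weak in low dimensions. Proposition~\ref{propUCP} is a version that
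depends only on the sum of the heights of the peaks.

The paper is organized as follows. Section~\ref{secpre} fixes notation and
states what we take from \cite{GHK}. Section~\ref{secUCP} proves the unique
continuation estimate, and Section~\ref{secF} the lower bound on the forces.
The Wegner estimate, including a conditional version, is in
Section~\ref{secW}. Section~\ref{secdecay} derives exponential decay at a fixed
energy, and Section~\ref{secend} finishes the proofs of the two theorems.

\section{Preliminaries}\label{secpre}

\subsection{Notation and standard facts}

Functions are real valued unless stated otherwise. We write $\norm\psi_U$ for
the norm of $\L^2(U)$, and $\H^{-1}(U)$ for the dual of $\H^1_0(U)$. A
\emph{cell} is a box $\La_1(x)$ with $x\in\Z^d$, and we identify it with $x$.
Outside Section~\ref{secUCP}, $|x-y|$ is the distance in the maximum norm.
Balls $B(x,r)$ and norms of gradients are always Euclidean.

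Since $V\ge0$, for $U\Subset U'$ we have the Caccioppoli inequality
\beq\label{cacc}
\norm{\nabla\phi}_U\le C\big(\norm\phi_{U'}+\norm{(H-E)\phi}_{\H^{-1}(U')}\big),
\eeq
where $C$ depends only on the distance from $U$ to $\partial U'$ and on an upper
bound for $E$. For the same reason, in every configuration,
\beq\label{weyl}
\norm{\chi_xP([0,E])}_2\le C_E,\qquad \tr\chi_{[0,E]}(H_L)\le C_EL^d .
\eeq
For $\psi,\vphi\in\H^1_{\rm loc}$, the effect of moving an impurity is given by
\beq\label{move}
\int(u_{y'}-u_y)\psi\vphi=\int_0^1(y'-y)\cdot
\Big(\int u_{y+s(y'-y)}\nabla(\psi\vphi)\Big)\di s .
\eeq

We use the Mecke formula \cite[Chapter~4]{LP}. For disjoint bounded sets
$A_1,\dots,A_n$ and $G\ge0$, with $\zeta=(\zeta_1,\dots,\zeta_n)$,
\beq\label{mecke}
\E\sum_{\zeta_i\in X\cap A_i}G(\zeta,X)
=\vrho^n\,\E\int_{A_1\times\dots\times A_n}G(\zeta,X\cup\zeta)\di\zeta .
\eeq
It also holds conditionally on the points outside any set containing the
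$A_i$. Several events below assert the existence of an element of a separable
Hilbert space satisfying Borel conditions. Such events are analytic, hence
measurable in the completed probability space.

\subsection{Good boxes and clean sites}

Fix an integer $q_0>2/\delta_-$ and put $K=4(q_0+2)^du_+/u_-$. The next
definition involves an energy $E\in[0,E_*]$ and parameters $m,\sigma,M,L_0$.

\begin{definition}
The box $\La_L(x)$ is \emph{good} if all $\phi\in\H^1(\La_L(x))$ satisfy
\beq\label{good}
\norm\phi_{\La_{L/2}(x)}\le\e^{-mL}\norm\phi_{\La_L(x)}
+\e^{L^\sigma}\norm{(H-E)\phi}_{\H^{-1}(\La_L(x))}.
\eeq
For $\ell=2^kL_0$, a point $x\in2L_0\Z^d$ is an \emph{$\ell$-clean site} if
\begin{enumerate}
\item[(C1)] $X\cap\La_1(x)\ne\emptyset$, and $M\le V\le KM$ on $\La_5(x)$;
\item[(C2)] the Dirichlet restriction of $H$ to $\La_{L_0}(x)$ is at least $2E_*$;
\item[(C3)] $\La_{2^iL_0}(x)$ is good for $0\le i\le k$.
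\end{enumerate}
\end{definition}

These properties depend only on $X\cap\La_{L+1}(x)$ and $X\cap\La_{\ell+1}(x)$,
respectively.

\begin{proposition}\label{propinput}
Let $M_0\ge1$. Suppose that either
\begin{enumerate}
\item[(a)] $\vrho$ is given, $L_0$ is a large enough integer, and
$E_*=E_*(L_0)\le1$ is suitably chosen; or
\item[(b)] $E_*>0$ is given, $\vrho$ is large enough, and $L_0=\lceil\vrho\rceil$.
\end{enumerate}
Then there are $\sigma\in\,]0,1[$, independent of $L_0$, and $m\le1$, $M$ and
$p_0>0$, with
\[
\min\{m,E_*\}\ge(\log L_0)^{-4},\qquad \max\{M_0,2E_*\}\le M\le L_0^2,
\]
such that for all $E\in[0,E_*]$, $L\ge L_0$ and $\ell=2^kL_0$,
\beq\label{input}
\P\{\La_L(x)\text{ is good}\}\ge1-L^{-1/2},\qquad
\P\{x\text{ is $\ell$-clean}\}\ge p_0 .
\eeq
\end{proposition}

\begin{proof}
Let $H'_\La$ be the Dirichlet operator on a box $\La$ with the impurities
$X\cap\La$. Propositions 4.1, 4.3 and 5.1 of \cite{GHK} give the following in
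both cases. There are $\sigma'<1$ and $m'\ge c\sqrt{E_*}$ such that, for
$E\in[0,E_*]$ and $L\ge L_0$, with probability at least $1-L^{-1/2}$ the
resolvent $G=(H'_{\La_L}-E)^{-1}$ satisfies
\[
\norm G\le2\e^{L^{\sigma'}},\qquad
\norm{\chi_yG\chi_{y'}}\le2\e^{-m'|y-y'|}\quad\text{for }|y-y'|\ge L/10 .
\]
In case (a), $E_*$ is the energy $E_{L_0}$ of \cite[Proposition~4.1]{GHK}, which
is of order $(\log L_0)^{-2(d+1)/d}$. Moreover, $H'_{\La_{L_0}}\ge2E_*$ with
probability at least $1-L_0^{-1/2}$; see Lemma~4.2 and the proofs of
Propositions 4.1 and 4.3 there. This last inequality implies (C2).

Take a cutoff $\chi$ equal to $1$ on $\La_{L-6}$ and supported in $\La_{L-3}$,
where the two potentials agree. Then
$\chi\phi=G(\chi(H-E)\phi+[H,\chi]\phi)$. The norm of $G$ from $\H^{-1}$ to
$\L^2$ is at most $C(1+\norm G)$. Hence \eqref{cacc} gives \eqref{good} with
$m=\min\{1,m'/5\}$ and any $\sigma\in\,]\sigma',1[$.

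Divide $\La_7(x)$ into cubes of side $1/q_0$. If each contains between $n$ and
$4n$ points, (C1) holds with $M=u_-n$. In case (a), fix $n$ with
$u_-n\ge\max\{M_0,2\}$; this event has a positive probability that does not
depend on $L_0$. In case (b), take $n=\lceil\vrho q_0^{-d}/2\rceil$; its
probability then tends to one. The probability that (C2) or (C3) fails is at
most $5L_0^{-1/2}$, so \eqref{input} follows.
\end{proof}

For the rest of the paper we are in case (a) or (b), with
\beq\label{M0}
M_0=\max\{1,100\sqrt d\,u_+b^2\},\qquad \gamma=m/100,\qquad E_0=E_*/2,
\eeq
where $b=b(d,20K)$ is the integer of Lemma~\ref{lemporous}. We take $L_0$ so
large that
\beq\label{L0}
C'L^{d+2}\e^{L^\sigma}\le\e^{\gamma L/2}\quad\text{for all }L\ge L_0,
\eeq
where $C'$, which depends only on $d$, $u$ and an upper bound for $E_*$, is
large enough for the proof of Lemma~\ref{lemstable}. These parameters are now
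fixed. Constants $C,c>0$ may depend on them, but are uniform in $E\in[0,E_*]$.

\section{Unique continuation in the presence of large clusters}\label{secUCP}

In this section $|\cdot|$ is the Euclidean norm, $\scal z=(1+|z|^2)^{1/2}$, and
$B_s=B(0,s)$. Constants depend only on $d$ and $\eps$, and $o(\cdot)$ refers to
$s\to\infty$, uniformly in the other data. The numerical exponents have not
been optimized. The point is that the loss $s^{2.02}$ is smaller than the total
height $s^{2.1}$ of the peaks.

\begin{proposition}\label{propUCP}
Let $0<\eps\le10^{-3}$ and $s\ge s_0(d,\eps)$. Suppose that on $B_{4s}$
\[
|W|\le s+\sum_{j\in\Z^d}W_j\chi_j,\qquad W_j\ge0,\qquad\sum_jW_j\le s^{2.1}.
\]
If $\psi\in\H^2(B_{4s})$ and $\Delta\psi=W\psi+f$, then for all $t\ge s^{2.02}$,
\beq\label{ucp}
\norm\psi_{B_s}\le\e^{ts^{4\eps}}\big(\norm\psi_{B_{1/s}}+\norm f_{B_{4s}}\big)
+\e^{-t}\norm\psi_{B_{4s}}.
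\eeq
\end{proposition}

We use Carleman's method with H\"ormander's pseudoconvexity condition
\cite[Chapter~VIII]{Ho} and a weight adapted to $W$. Weights with many poles
were used in two dimensions in \cite{DF}. Here we must also keep the weight
free of critical points. Let $\cA=\{1/(8s)\le|x|\le4s\}$ and
$\lambda(x)=\min\{1,|x|\}$.

\begin{lemma}\label{lemweight}
For $\tau\ge s^{2.02}$ there are smooth functions
$\vphi=\tau|x|^{-\eps}+\vphi_1$ and $\kappa$ on $\cA$, with
$0\le\vphi_1\le Cs^2$ and $0<\kappa\le\tau^3$, such that
\begin{gather}
|D^i\vphi|\le C\kappa\lambda^{2-i}\quad(i=2,3,4),\qquad
|\nabla\kappa|\le C\kappa/\lambda,\label{W1}\\
\vphi''(\mathbf n,\mathbf n)+\vphi''(\xi,\xi)\ge c\kappa\quad\text{for }
\mathbf n=\nabla\vphi/|\nabla\vphi|\text{ and unit }\xi\perp\mathbf n,\label{W2}\\
\kappa\lambda^2\ge cs^{0.01},\qquad|\nabla\vphi|^2\ge cs^{0.01}\kappa,\qquad
|W|\le Cs^{-0.005}\sqrt\kappa\,|\nabla\vphi| .\label{W3}
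\end{gather}
\end{lemma}

\begin{proof}
Call a pair $(\omega,\kappa)$ of positive functions \emph{admissible} if
\[
|D^i\omega|+|\nabla\kappa|\le C\kappa\quad(i=2,3,4),\qquad
|\nabla\omega|^2\le C\omega\kappa,
\]
and the trace of $D^2\omega$ on every two-dimensional plane is at least
$c\kappa$. Translations and positive superpositions preserve admissibility with
the same constants; for the second inequality use Cauchy--Schwarz. For a unit
vector $e$, let $v=\scal z+z\cdot e$, and put
\[
\omega_0=\scal z^{0.01},\quad\kappa_0=\scal z^{-1.99},\qquad
\omega_e=(1+v)^{0.51},\quad\kappa_e=(1+v)^{-0.49}\scal z^{-1}.
\]
With $\hat z=z/\scal z$ we have $|\nabla v|^2\le2v/\scal z$ and
\begin{align*}
D^2\omega_0&=0.01\,\kappa_0\,(1-1.99\,\hat z\otimes\hat z),\\
D^2\omega_e&=0.51\,\kappa_e\Big(1-\hat z\otimes\hat z
-0.49\,\tfrac{\scal z}{1+v}\nabla v\otimes\nabla v\Big).
\end{align*}
Also $|D^iv|\le C/\scal z$ for $i=2,3,4$. It follows that both pairs are
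admissible. Furthermore,
\beq\label{jet}
e\cdot\nabla\omega_e=0.51\,v\kappa_e\ge c\chi_0,\qquad
|\nabla\omega_e|\le C\scal z^{-0.49}.
\eeq

Discard the cells that do not meet $B_{4s}$. Call $j$ \emph{high} if
$W_j>s^{1.87}$. For high $j$ set $\tau_j=s^{0.01}W_j^{2/3}$ and $e_j=-j/|j|$,
with $e_0$ arbitrary. Then $\sum\tau_j\le s^{1.49}$. Writing $x=j+(x-j)$ and
using \eqref{jet}, we get on $B_{4s}$
\beq\label{high}
-x\cdot\nabla\sum_{j\text{ high}}\tau_j\omega_{e_j}(x-j)
\ge c\sum_{j\text{ high}}\tau_j|j|\chi_j-Cs^2 .
\eeq

The remaining $j$ satisfy $\sum W_j^2\le s^{3.97}$. Let
$U=\sum W_j\vartheta(\cdot-j)$, summed over these $j$, where $\vartheta$ is
continuous and $\chi_{\La_1}\le\vartheta\le\chi_{\La_2}$. Let $\mathcal M$ be
the weak-$*$ compact convex set of positive measures on $\overline{B_{4s}}$
with mass $s^{1.99}$. For $\mu\in\mathcal M$ define
\[
\Psi(x,\mu)=C_1s^2-x\cdot\nabla(\omega_0*\mu)(x)
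-s^{1.005}\,U(x)\,(\kappa_0*\mu)(x)^{-1/2}.
\]
Since $\nabla\omega_0$ is odd,
\[
\int x\cdot\nabla(\omega_0*\mu)\di\mu
=\tfrac12\iint(x-y)\cdot\nabla\omega_0(x-y)\di\mu(x)\di\mu(y)\le Cs^{3.99}.
\]
Since $\kappa_0*\mu\ge c\mu(\La_2(j))$ on $\La_2(j)$,
\[
\int U(\kappa_0*\mu)^{-1/2}\di\mu\le C\sum W_j\,\mu(\La_2(j))^{1/2}
\le Cs^{1.985}s^{0.995}=Cs^{2.98}.
\]
Thus, for $C_1$ large, $h(\mu,\mu')=\int\Psi(x,\mu)\di\mu'(x)$ satisfies
$h(\mu,\mu)\ge0$ on $\mathcal M$. It is continuous in $\mu$ and affine in
$\mu'$. Ky Fan's inequality \cite{F} states that, for such a function on a
compact convex set, some $\mu$ has $h(\mu,\mu')\ge0$ for all $\mu'$. Taking
point masses for $\mu'$, we obtain $\Psi(\cdot,\mu)\ge0$ on $B_{4s}$.

With this $\mu$, set
\[
\vphi_1=\omega_0*\mu+\sum_{j\text{ high}}\tau_j\omega_{e_j}(\cdot-j),\qquad
\kappa_1=\kappa_0*\mu+\sum_{j\text{ high}}\tau_j\kappa_{e_j}(\cdot-j).
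\]
This pair is admissible, with $\vphi_1\le Cs^2$ and $\kappa_1\le Cs^{1.99}$.
Let $\vphi_r=\tau|x|^{-\eps}$, $\kappa_r=\tau|x|^{-2-\eps}$ and
$\kappa=\kappa_r+\kappa_1$. Then \eqref{W1} is clear. Since
$\vphi_r\ge cs^{2.019}$ on $\cA$, \eqref{high} and $\Psi\ge0$ give
\[
|x||\nabla\vphi|\ge-x\cdot\nabla\vphi\ge\tfrac\eps2\vphi_r
+c\sum_{j\text{ high}}\tau_j|j|\chi_j+s^{1.005}U\kappa_1^{-1/2}.
\]
In particular $|\nabla\vphi|\ge cs^{1.019}$ and
$|\nabla\vphi|^2\ge c\vphi_r\kappa_r$, and the first two bounds in \eqref{W3}
follow. We also get $\sqrt\kappa|\nabla\vphi|\ge c(s^{1.019}+s^{0.005}U)$. On a
high cell $j\ne0$ we have
$\sqrt\kappa|\nabla\vphi|\ge c\tau_j^{3/2}=cs^{0.015}W_j$, and on the cell $0$
we have $\sqrt\kappa|\nabla\vphi|\ge c\tau^{3/2}\ge cs^3$. This proves the third
bound.

Finally, $D^2\vphi_r=\eps\kappa_r((2+\eps)|x|^{-2}x\otimes x-1)$. If
$|\nabla\vphi_1|\le c_1|\nabla\vphi_r|$ with $c_1$ small, then $\mathbf n$ is
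nearly radial and $\vphi_r$ contributes at least $\eps^2\kappa_r/2$ to
\eqref{W2}. Otherwise
$\kappa_1\ge c|\nabla\vphi_1|^2/\vphi_1\ge cs^{0.019}\kappa_r$, and the
contribution of $\vphi_1$ dominates. In both cases \eqref{W2} holds.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propUCP}]
Apply the lemma with $\tau=ts^{2\eps}$, and let $h(x)=s^{0.001}\kappa(x)^{-1/2}$.
Fix $x_0$ with $1/(2s)\le|x_0|\le2s$. Let $h$, $\kappa$, $\mathbf n$ and
$k=|\nabla\vphi|$ now denote the values at $x_0$. By \eqref{W1} and \eqref{W3},
$h=o(\lambda(x_0))$, and on $B(x_0,4h)$
\begin{gather*}
\kappa(x)=\kappa+o(\kappa),\qquad\vphi''=\vphi''(x_0)+o(\kappa),\qquad
\nabla\vphi=k\mathbf n+o(k),\\
\Delta^2\vphi=o(\kappa k^2),\qquad W=o(\sqrt\kappa\,k),\qquad\kappa=o(k^2).
\end{gather*}

We claim that every $g\in\H^2$ supported in $B(x_0,2h)$ satisfies
\beq\label{carl}
\norm{\e^\vphi\Delta\e^{-\vphi}g}^2\ge c\kappa\,\mathcal N^2,\qquad
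\mathcal N^2=k^2\norm g^2+\norm{\nabla g}^2 .
\eeq
Write $\e^\vphi\Delta\e^{-\vphi}=\mathsf S+\mathsf A$, with
$\mathsf S=\Delta+|\nabla\vphi|^2$ and
$\mathsf A=-2\nabla\vphi\cdot\nabla-\Delta\vphi$. The left side of \eqref{carl}
equals
\[
\norm{\mathsf Sg}^2+\norm{\mathsf Ag}^2+\int\Big(4\vphi''(\nabla g,\nabla g)
+4\vphi''(\nabla\vphi,\nabla\vphi)g^2-(\Delta^2\vphi)g^2\Big).
\]
The integral is $O(\kappa\mathcal N^2)$, so we may assume that
$\norm{\mathsf Sg}+\norm{\mathsf Ag}\le C\sqrt\kappa\,\mathcal N=o(k\mathcal N)$.
The bound on $\mathsf Ag$ gives $\norm{\mathbf n\cdot\nabla g}=o(\mathcal N)$.
The bound on $\scal{g,\mathsf Sg}$ then gives
$k^2\norm g^2=\norm{\nabla^\perp g}^2+o(\mathcal N^2)$, where $\nabla^\perp g$
is the component of $\nabla g$ orthogonal to $\mathbf n$. Up to
$o(\kappa\mathcal N^2)$, the integral is therefore
\[
4\int\Big(\vphi''(x_0)(\nabla^\perp g,\nabla^\perp g)
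+\vphi''(x_0)(\mathbf n,\mathbf n)|\nabla^\perp g|^2\Big),
\]
and \eqref{carl} follows from \eqref{W2}.

Take $g=\chi\e^\vphi\psi$, where $\chi$ is a standard cutoff between $B(x_0,h)$
and $B(x_0,2h)$. Since $|W|+h^{-2}\le k^2$, testing the equation with a cutoff
times $\e^{2\vphi}\psi$ gives
\[
\norm{\e^\vphi\nabla\psi}_{B(x_0,2h)}\le Ck\norm{\e^\vphi\psi}_{B(x_0,3h)}
+Ck^{-1}\norm{\e^\vphi f}_{\cA}.
\]
As $h^{-1}=o(\sqrt\kappa)$ and $W=o(\sqrt\kappa\,k)$, \eqref{carl} yields
\[
\norm{\e^\vphi\psi}_{B(x_0,h)}\le o(1)\norm{\e^\vphi\psi}_{B(x_0,3h)}
+\norm{\e^\vphi f}_{\cA}.
\]
Let $\Theta(x)=\norm{\e^\vphi\psi}_{B(x,h(x))}$ for $1/(4s)\le|x|\le3s$. A
bounded number of these balls cover $B(x_0,3h)$, so
$\Theta(x_0)\le\frac12\sup\Theta+\norm{\e^\vphi f}_{\cA}$. Hence $\sup\Theta$ is
at most $2\norm{\e^\vphi f}_{\cA}$ plus the supremum of $\Theta$ over the points
with $|x|<1/(2s)$ or $|x|>2s$.

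We have $\vphi\le2\tau s^\eps$ on $\cA$, $\vphi\ge\tau s^{-\eps}$ for
$|x|\le s$, and $\vphi\le\tau(3s/2)^{-\eps}+Cs^2$ for $|x|\ge3s/2$. At most
$\tau^C$ of the balls are needed to cover $B_s\setminus B_{1/s}$. Therefore
\[
\norm\psi_{B_s}\le\tau^C\e^{2\tau s^\eps}\big(\norm\psi_{B_{1/s}}+\norm f_{B_{4s}}\big)
+\tau^C\e^{-c\tau s^{-\eps}+Cs^2}\norm\psi_{B_{4s}},
\]
which implies \eqref{ucp}.
\end{proof}

\section{A lower bound on the forces}\label{secF}

\begin{definition}
For odd $R$ and $E\in[0,E_*]$, let $\cF_R$ be the event that some
$\psi\in\H^1(\La_R)$ satisfies
\begin{enumerate}
\item[(F1)] $\norm{\chi_0\psi}=1$, and $\norm{\chi_x\psi}\le\e^{\gamma|x|}$ for
all cells $x$ of $\La_R$;
\item[(F2)] $\norm{(H-E)\psi}_{\H^{-1}(\La_R)}\le\e^{-R}$;
\item[(F3)] $|F_\psi(\zeta)|\le\e^{-R}$ for all $\zeta\in X\cap\La_{R/2}$, with
at most one exception.
\end{enumerate}
The same event with center $z\in\Z^d$ is denoted by $\cF_R(z)$.
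\end{definition}

\begin{proposition}\label{propF}
There is an odd $R_0$ such that $\P\{\cF_R\}\le\exp(-R^{1.001})$ for all odd
$R\ge R_0$ and all $E\in[0,E_*]$.
\end{proposition}

\subsection{Porosity and stability}

The first lemma says that the gradient of a strictly subharmonic function is
small only on a porous set. See \cite{Ste} for related sublevel set estimates.

\begin{lemma}\label{lemporous}
Given $A\ge1$, there is an integer $b=b(d,A)\ge2$ with the following property.
Let $0<h\le r_0/(4d)$, and let $g\in C^2(B(y,r_0))$ satisfy $1\le\Delta g\le A$
and $|g|\le r_0^3/h$. Divide a cube $\cC\ni y$ of side $h$ into $b^d$ equal
subcubes. Then $|\nabla g|>h/b$ throughout one of them.
\end{lemma}

\begin{proof}
By scaling, assume $y=0$ and $h=1$. Write $g=g_1+g_2+g_3$, where $g_1$ and $g_2$
are the Newtonian potentials of $\Delta g$ restricted to $B(0,2d)$ and to its
complement in $B(0,r_0)$. Then $g_3$ is harmonic and $|g_3|\le C_dAr_0^3$. On
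$\cC$ we have $|D^3(g_2+g_3)|\le C_dA$ and
$\norm{\nabla g_1}_{C^{1/2}}\le C_dA$. So $\nabla g$ is an affine map plus a map
with $C^{1/2}$ norm at most $C_dA$.

Suppose every subcube contains a point where $|\nabla g|\le1/b$. The affine map
is at most $C_dA$ at these points, hence on all of $\cC$ if $b$ is large. Thus
$\norm{\nabla g}_{C^{1/2}(\cC)}\le C_dA$, and so $|\nabla g|\le C_dAb^{-1/2}$ on
$\cC$. For large $b$ this contradicts $\int_\cC\Delta g\ge1$, by the divergence
theorem.
\end{proof}

For a cell $y$, let $\Pi_y$ be the orthogonal projection onto the functions that
vanish outside $y$ and are constant on the pieces of a fixed subdivision of $y$
into equal cubes. By the Poincar\'e inequality and \eqref{cacc}, we can choose
the subdivision so that
\beq\label{poinc}
\norm{\chi_y\phi}\le4^{-d}\norm\phi_{\La_3(y)}
+\norm{(H-E)\phi}_{\H^{-1}(\La_3(y))}+\norm{\Pi_y\phi}.
\eeq
We also set $\tn\phi_x^2=\int_{\La_3(x)}(|\nabla\phi|^2+M\phi^2)$. It is
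essential in the next lemma that the constant $3$ does not depend on $M$.

\begin{lemma}\label{lemstable}
Let $\ell=2^kL_0\le R/10$, let $S\subset\La_{R/2}$ be a set of $\ell$-clean
sites, and let $0\le\eta\le\e^{-\ell}a$. Suppose $\phi\in\H^1(\La_R)$ satisfies
$(H-E)\phi=f_*+\sum_{x\in S}f_x$, where
\[
\norm{f_*}_{\La_R}\le\eta,\qquad
|\scal{f_x,\vphi}|\le a\e^{2\gamma|x|}\tn\vphi_x\quad\text{for all }\vphi\in\H^1 .
\]
Suppose also that every cell $y$ of $\La_R$ has one of these properties:
\begin{enumerate}
\item $\norm{\chi_y\phi}\le\eta\e^{2\gamma|y|}$;
\item $y\in\La_{R/2}$ and $\norm{\Pi_y\phi}\le\eta$;
\item $y\in\La_{R/2}$ and $\La_\ell(y)$ is good.
\end{enumerate}
Then $\tn\phi_x\le3a\e^{2\gamma|x|}$ for all $x\in S$.
\end{lemma}

\begin{proof}
Let $A=\max_y\e^{-2\gamma|y|}\norm{\chi_y\phi}$. For $y\in\La_{R/2}$ and
$L_0\le L\le\ell$, \eqref{L0} and $M\le L_0^2$ give
\beq\label{sources}
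\e^{L^\sigma}\norm{(H-E)\phi}_{\H^{-1}(\La_L(y))}\le\e^{2\gamma L}a\e^{2\gamma|y|},
\qquad\norm\phi_{\La_L(y)}\le\e^{2\gamma L}A\e^{2\gamma|y|}.
\eeq
At a cell where the maximum is attained, use property (1), \eqref{poinc} or
\eqref{good}, as the case may be. This gives $A\le A/2+2\e^{2\gamma\ell}a$.

Fix $x\in S$ and put $a'=a\e^{2\gamma|x|}$. We now know that
$\norm\phi_{\La_L(x)}\le\e^{5\gamma L}a'$ for $L=\ell$. By (C3) and
\eqref{sources}, this bound passes from $L$ to $L/2$, because
$\e^{-mL+5\gamma L}+\e^{2\gamma L}\le\e^{5\gamma L/2}$. So it holds for $L=L_0$.

Let $\phi_1\in\H^1_0(\La_{L_0}(x))$ solve $(H-E)\phi_1=f_x$. By (C2),
$H-E\ge H/2\ge E_*$ on this box. Hence, by (C1),
\[
\tfrac12\tn{\phi_1}_x^2\le\scal{\phi_1,(H-E)\phi_1}\le a'\tn{\phi_1}_x .
\]
It follows that $\tn{\phi_1}_x\le2a'$ and $E_*\norm{\phi_1}^2\le2a'^2$. The
function $\phi_2=\phi-\phi_1$ solves $(H-E)\phi_2=f_*$ in $\La_{L_0}(x)$, since
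the other sites are at distance at least $2L_0$. This box is good, so
\[
\norm{\phi_2}_{\La_5(x)}\le\e^{-mL_0}\big(\e^{5\gamma L_0}+2E_*^{-1/2}\big)a'
+\e^{L_0^\sigma}\eta\le\e^{-\gamma L_0}a'.
\]
Now \eqref{cacc} and \eqref{L0} give $\tn{\phi_2}_x\le a'$.
\end{proof}

\subsection{Proof of Proposition~\ref{propF}}

Throughout, $R$ is large.

\smallskip
\emph{Step 1: typical configurations.}
Choose an odd $r$ between $R^{0.501}$ and $2R^{0.501}$, and $\ell=2^kL_0$
between $R^{1/(10^4d)}$ and $2R^{1/(10^4d)}$. The boxes $\La_r(x)$ with
$x\in r\Z^d$ are called \emph{blocks}. A cell $y$ is \emph{bad} if $\La_\ell(y)$
is not good. We call $X$ \emph{typical} if
\begin{enumerate}
\item[(T1)] the cells of $\La_{R+2}$ with more than $\log R$ points contain at
most $R^{1.0015}$ points in total;
\item[(T2)] each block in $\La_R$ contains at most $2\ell^{-1/2}r^d$ bad cells;
\item[(T3)] each block in $\La_R$ contains at least $cr^d$ $\ell$-clean sites.
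\end{enumerate}
The number $n_y$ of points in a cell satisfies
$\E\exp(n_y1_{\{n_y>\log R\}})\le1+CR^{-d}$. So (T1) fails with probability at
most $C\exp(-R^{1.0015})$. For (T2) and (T3), split the cells and the sites into
residue classes modulo $2\ell$. Within a class the events in \eqref{input} are
independent. By Hoeffding's inequality, the probability of failure is at most
$R^C\exp(-c\ell^{-1-d}r^d)$. As $d\ge2$, we have
$\ell^{-1-d}r^d\ge R^{1.0018}$. It therefore suffices to consider typical $X$.

\smallskip
\emph{Step 2: choice of a level.}
Let $\psi$ satisfy (F1)--(F3). Subtract from $\psi$ the solution
$\psi_1\in\H^1_0(\La_R)$ of $(H+1)\psi_1=(H-E)\psi$, which has $\H^1$ norm at
most $\e^{-R}$. By \eqref{cacc}, the new function $\psi$ satisfies
\beq\label{psi}
\norm{\chi_0\psi}\ge\tfrac12,\quad\norm{\chi_x\psi}\le2\e^{\gamma|x|},\quad
\norm{(H-E)\psi}_{\La_R}\le\e^{-R/2},\quad|F_\psi(\zeta)|\le\e^{-R/2},
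\eeq
the last for the same $\zeta$ as in (F3). In particular, $\psi\in\H^2_{\rm loc}$.

For $1\le t\le R^{0.995}$, let $\cV(t)$ be the set of blocks that contain a cell
$y$ of $\La_R$ with $\norm{\chi_y\psi}\ge\e^{2\gamma|y|-t}$. Such a cell has
$\gamma|y|\le t+1$. Thus $\cV(t)$ is nonempty and its blocks lie in $\La_{R/4}$.

Let $J=10^5d^2$, $\eps=1/(2000J)$, and $t_i=R^{0.99+10i\eps}$ for $0\le i\le J$.
Since $\ell^{J/4}>R^d$, there is $i<J$ such that $t=t_i$ and $t'=t_{i+1}$ satisfy
$\#\cV(t')\le\ell^{1/4}\#\cV(t)$. Put $n=tR^{5\eps}$, so that $t\ll n\ll t'\ll R$.

Let $S$ be the set of $\ell$-clean sites in the blocks of $\cV(t)$, omitting the
one, if any, whose cell contains the exceptional point of (F3). Let $\cB$ be the
set of bad cells in the blocks of $\cV(t')$. By (T2) and (T3),
\beq\label{count}
\#S\ge cr^d,\qquad\#\cV(t')\le\#S,\qquad\#\cB\le C\ell^{-1/4}\#S .
\eeq
For each $x\in S$ choose a point $\zeta_x\in X\cap\La_1(x)$.

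\smallskip
\emph{Step 3: the size of $\psi$ at the chosen impurities.}
Define
\[
Q(y)=\int u_y\big(|\nabla\psi|^2+M\psi^2\big),\qquad Q_x=Q(\zeta_x).
\]
Fix $x\in S$, and let $y$ be a cell in the same block with
$\norm{\chi_y\psi}\ge\e^{2\gamma|y|-t}$. We apply Proposition~\ref{propUCP} to
$z\mapsto\psi(\zeta_x+Dz)$, with $s=R^{0.49}$, $D=dr/s$, and $2t$ in place of
$t$. Note that $t\ge s^{2.02}$. By (T1), the potential $D^2(V-E)$ is bounded by
$CD^2\log R\le s$ plus peaks of total height $CD^2R^{1.0015}\le s^{2.1}$.

The ball $B(\zeta_x,sD)$ contains the cell $y$, and
$\norm\psi_{B(\zeta_x,4sD)}\le\e^{\gamma|y|+Cr}$. Since $r\ll t$, the last term
of \eqref{ucp} can be absorbed on the left. We conclude that
$\norm\psi_{B(\zeta_x,D/s)}\ge\e^{-n/3}$. As $D/s\to0$, \eqref{u} gives
$Q_x\ge\e^{-n}$.

By (C1) and elliptic regularity,
$\norm\psi_{\H^2(\La_3(x))}\le C\e^{\gamma|x|}\le\e^{Ct}$. Hence $g_\psi$ is
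$C^2$ near $\zeta_x$, and there $g_\psi$, $Q$ and $|\nabla Q|$ are at most
$\e^n$. We have
\[
\Delta g_\psi(y)=2\int u_y\big(|\nabla\psi|^2+(V-E)\psi^2-\psi\,(H-E)\psi\big),
\]
and $M/2\le V-E\le KM$ on $\La_5(x)$. Therefore, with $r_0=\e^{-3n}$,
\beq\label{subh}
\tfrac12Q_x\le Q\le2Q_x,\qquad\tfrac14Q_x\le\Delta g_\psi\le5KQ_x
\qquad\text{on }B(\zeta_x,r_0).
\eeq
Define the integer $q_x$ by
\beq\label{qx}
b^{q_x}\le\e^{-2\gamma|x|}\sqrt{Q_x}<b^{q_x+1}.
\eeq
Then $|q_x|\log b\le n+\log b$.

\smallskip
\emph{Step 4: classes.}
We call a triple $(X,(\zeta_x)_{x\in S},\psi)$ as above a \emph{witness}. Its
\emph{class} consists of $i$, $S$, $\cV(t')$, $\cB$, the integers $q_x$, and the
vectors $\Pi_y\psi$ for $y\in\cB$, rounded so that two vectors with the same
rounding differ by at most $\e^{-t'}$. These vectors have fixed dimension and
norm at most $\e^{Ct'}$. By \eqref{count}, the number of classes with given $i$
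and $\#S$ is at most
\beq\label{classes}
\exp\big(C(\log R+\ell^{-1/4}t')\,\#S\big).
\eeq

Fix a class and a configuration $X$. Let $\cZ$ be the set of those
$\zeta\in\prod_{x\in S}\La_1(x)$ for which $(X\cup\zeta,\zeta,\psi)$ is a
witness of this class for some $\psi$. We shall show that, uniformly in $X$,
\beq\label{volume}
|\cZ|\le\exp(-ct'\,\#S).
\eeq
By \eqref{mecke}, the probability that the class occurs is then at most
$\vrho^{\#S}\exp(-ct'\#S)$. Since $\log R+\ell^{-1/4}t'=o(t')$, we can sum over
the classes using \eqref{classes}, and then over $i$ and $\#S\ge cr^d$. The
result is at most $\exp(-cr^d)\le\exp(-cR^{1.002})$, which proves the
proposition.

\smallskip
\emph{Step 5: proof of \eqref{volume}.}
Let $j$ be an integer with $15n\le j\log b\le t'/2$. Divide each $\La_1(x)$ into
equal cubes of side $h_x=b^{-j-q_x}$; note that $\e^{-t'}\le h_x\le\e^{-13n}$.
A product of such cubes is a \emph{box of generation $j$}. It splits into
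$b^{d\#S}$ boxes of generation $j+1$.

Suppose $\zeta,\zeta'\in\cZ$ lie in the same box of generation $j$, with
corresponding functions $\psi,\psi'$. Let $Q$ and $Q_x$ refer to $\psi$. Let
$H'$ be the operator for $X\cup\zeta'$, and put $\phi=\psi'-\psi$. Then
\[
(H'-E)\phi=f_*+\sum_{x\in S}f_x,\qquad\norm{f_*}\le2\e^{-R/2},\qquad
f_x=(u_{\zeta_x}-u_{\zeta'_x})\psi .
\]
For $y\in B(\zeta_x,r_0)$, Cauchy--Schwarz and \eqref{subh} give
\beq\label{bilinear}
\Big|\int u_y\nabla(\psi\vphi)\Big|\le\sqrt{2u_+Q_x/M}\;\tn\vphi_x .
\eeq
By \eqref{move} and \eqref{qx}, the $f_x$ satisfy the hypothesis of
Lemma~\ref{lemstable} with $a=\sqrt{2du_+/M}\,b^{1-j}$.

We apply that lemma to $H'$ with $\eta=2\e^{-t'}\le\e^{-\ell}a$. The two
witnesses have the same class. So the cells outside the blocks of $\cV(t')$ have
property (1), the cells of $\cB$ have property (2), and all other cells have
property (3). Using \eqref{qx} again, we obtain
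\[
\tn\phi_x\le3a\e^{2\gamma|x|}\le3\sqrt{2du_+/M}\;b\,h_x\sqrt{Q_x}.
\]
Now $\psi'^2-\psi^2=2\psi\phi+\phi^2$. By \eqref{psi}, \eqref{bilinear} and the
choice \eqref{M0} of $M_0$,
\[
|\nabla g_\psi(\zeta'_x)|\le\e^{-R/2}+12\sqrt d\,u_+bM^{-1}Q_xh_x+CQ_xh_x^2
\le\frac{Q_xh_x}{4b}\qquad\text{for all }x\in S .
\]

Keep $(\zeta,\psi)$ fixed and let $\zeta'$ vary. By \eqref{subh},
Lemma~\ref{lemporous} applies to $4g_\psi/Q_x$ with $A=20K$ and $h=h_x$. For
each $x$ it gives one subcube in which $\zeta'_x$ cannot lie. Hence at most
$(b^d-1)^{\#S}$ children of any box of generation $j$ meet $\cZ$. The volume of
the union of the boxes that meet $\cZ$ thus shrinks by a factor
$(1-b^{-d})^{\#S}$ in each generation. There are at least $ct'$ generations, and
\eqref{volume} follows. \qed

\section{The Wegner estimate}\label{secW}

We work on $\T_L$ with $L$ large and odd, and $E\in[0,E_*]$. A \emph{weight} is
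a function $0<w\le1$, constant on cells, with $w(x)\le\e^{\gamma|x-y|}w(y)$ for
all cells $x,y$. We consider the eigenvalue problem
\beq\label{pencil}
(H_L-E)\psi_k=\lambda_kw^2\psi_k,
\eeq
where $\{w\psi_k\}$ is a measurably chosen real orthonormal eigenbasis of
$w^{-1}(H_L-E)w^{-1}$. All constants are independent of $w$ and $L$.

\subsection{Averaging over one impurity}

\begin{lemma}\label{lemtrace}
In every configuration,
$\sum_{\lambda_k\le2}\norm{\psi_k}^2_{\La_5(y)}\le Cw(y)^{-2}$.
\end{lemma}

\begin{proof}
Let $\vartheta(x)=\e^{-|x-y|}$. Testing \eqref{pencil} with $\vartheta\psi_k$
gives $\int\vartheta|\nabla\psi_k|^2\le C\int\vartheta\psi_k^2$ when
$\lambda_k\le2$. Divide the cells into cubes $\cC$ of a small fixed side. The
Poincar\'e inequality on these cubes lets us absorb the gradient term, so
\[
\int\vartheta\psi_k^2\le C\sum_\cC(\sup_\cC\vartheta)\Big(\int_\cC\psi_k\Big)^2 .
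\]
By Bessel's inequality, $\sum_k(\int_\cC\psi_k)^2\le\int_\cC w^{-2}$. Sum over
$\cC$ and use $2\gamma<1$.
\end{proof}

The next lemma is our version of the convexity argument of \cite{EH}.

\begin{lemma}\label{lemaverage}
Fix a configuration $X$, and let $\lambda_k,\psi_k$ refer to $X\cup\{\zeta\}$.
If $\cC$ is a cube of side $h\le1$ centered at $y$, and $0<\delta\le1$, then
\[
\int_\cC\sum_{|\lambda_k|\le\delta}|F_{\psi_k}(\zeta)|^2\di\zeta
\le C\delta\,h^{-2}w(y)^{-2}|\cC| .
\]
\end{lemma}

\begin{proof}
Let $\Phi$ be the convex $C^1$ function that vanishes on $[2\delta,\infty[$ and
has $\Phi''=\frac1{4\delta}\chi_{[-2\delta,2\delta]}$. Then $\Phi\ge0$ and
$-1\le\Phi'\le0$. Put $T(\zeta)=\sum_k\Phi(\lambda_k)$. Freeze the
eigenfunctions at $\zeta$ and write $g_k=g_{\psi_k}$. Peierls' inequality gives
\beq\label{peierls}
T(\zeta')\ge\sum_{\lambda_k\le2\delta}\Phi\big(\lambda_k+g_k(\zeta')-g_k(\zeta)\big),
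\eeq
with equality at $\zeta'=\zeta$. By Lemma~\ref{lemtrace} and the symmetry
between $\zeta$ and $\zeta'$, the oscillation of $T$ on $\La_3(y)$ is at most
$Cw(y)^{-2}$.

For $\lambda_k\le2$, \eqref{pencil} implies $\Delta(\psi_k^2)+C\psi_k^2\ge0$. In
the integral of this function against $u_{\zeta'}$ we may bound $u_{\zeta'}$ by
a smooth cutoff and integrate by parts. This gives
$\Delta g_k\le C\norm{\psi_k}^2_{\La_5(y)}$ on $\La_3(y)$.

Let $\Delta_\epsilon T(\zeta)$ be $2d\epsilon^{-2}$ times the mean of
$T-T(\zeta)$ over the sphere $\partial B(\zeta,\epsilon)$. For
$\zeta\in\La_2(y)$ and small $\epsilon$, \eqref{peierls}, convexity and
Lemma~\ref{lemtrace} give $\Delta_\epsilon T(\zeta)\ge-Cw(y)^{-2}$. Keeping the
quadratic terms of $\Phi$, we get
\[
\liminf_{\epsilon\to0}\Delta_\epsilon T(\zeta)\ge
\frac1{4\delta}\sum_{|\lambda_k|\le\delta}|\nabla g_k(\zeta)|^2-Cw(y)^{-2}.
\]
Take a smooth $\omega$ with $\chi_\cC\le\omega\le\chi_{\La_{2h}(y)}$ and
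$|D^2\omega|\le Ch^{-2}$. Then
\[
\int\omega\,\Delta_\epsilon T=\int(T-T(y))\,\Delta_\epsilon\omega
\le Ch^{d-2}w(y)^{-2}\qquad\text{for small }\epsilon,
\]
and Fatou's lemma completes the proof.
\end{proof}

\subsection{A local Wegner estimate}

We say that $\psi_k$ is \emph{centered} at the cell $z$ if
$\norm{\chi_x\psi_k}\le\e^{\gamma|x-z|}\norm{\chi_z\psi_k}$ for all cells $x$.
For $0<\delta\le1$ let
\[
Z_\delta(z)=\sum\big\{\norm{\chi_zw\psi_k}^4:\ |\lambda_k|\le\delta,\
\psi_k\text{ centered at }z\big\}.
\]
By Lemma~\ref{lemtrace}, $Z_\delta(z)\le C$. For $R\le L/2$ the event $\cF_R(z)$
makes sense on the torus, and Proposition~\ref{propF} applies to it.

\begin{proposition}\label{proplocal}
\emph{(a)} If $R$ is odd and
\beq\label{allowed}
R_0\le R\le L/2,\qquad\delta w(z)^2\le\e^{-2R},
\eeq
then
\[
\E\big\{Z_\delta(z)1_{\cF_R(z)^c}\,\big|\,X\setminus\La_R(z)\big\}
\le\e^{CR}\delta w(z)^2 .
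\]

\emph{(b)} For all $0<\delta\le1$, we have
$\E Z_\delta(z)\le C(\delta w(z)^2+\e^{-4L})$.
\end{proposition}

\begin{proof}
Let $\psi_k$ be counted in $Z_\delta(z)$, and put
$\hat\psi_k=\psi_k/\norm{\chi_z\psi_k}$. It satisfies (F1) with center $z$.
Enlarging $R_0$ if necessary, under \eqref{allowed} we have
\beq\label{half}
\norm{(H_L-E)\hat\psi_k}_{\La_R(z)}\le\delta w(z)^2R^{d/2}\e^{3\gamma R/2}
\le\tfrac12\e^{-R}.
\eeq
Call $\psi_k$ \emph{quiet at scale $R$} if $|F_{\hat\psi_k}(\zeta)|\le\e^{-R}$
for all $\zeta\in X\cap\La_{R/2}(z)$. In that case $\cF_R(z)$ occurs. Otherwise,
\beq\label{loud}
\norm{\chi_zw\psi_k}^4\le\e^{2R}w(z)^4\sum_{\zeta\in X\cap\La_{R/2}(z)}
|F_{\psi_k}(\zeta)|^2 .
\eeq
Part (a) follows by summing over $k$ and using \eqref{mecke} and
Lemma~\ref{lemaverage} with $h=1$.

For (b), let $R_i=3^iR_0$, $0\le i\le i_*$, be the scales of this form that
satisfy \eqref{allowed}. If there are none, the claim follows from
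$Z_\delta(z)\le C$. Since $3R_{i_*}$ violates \eqref{allowed}, the event
$\cF_{R_{i_*}}(z)$ contributes at most
\[
C\exp(-R_{i_*}^{1.001})\le C(\delta w(z)^2+\e^{-4L}).
\]
Outside this event, apply \eqref{loud} to each $\psi_k$ at the first scale $R_i$
at which it is not quiet. As in (a), the terms with $i=0$ contribute at most
$C\delta w(z)^2$.

Let $i\ge1$. By \eqref{mecke}, these terms contribute at most
\beq\label{level}
\e^{2R_i}w(z)^4\,\vrho\,\E\int_{A_i}\sum_{|\lambda_k|\le\delta}
|F_{\psi_k}(\zeta)|^2\di\zeta .
\eeq
Here $A_i$ is the set of $\zeta\in\La_{R_i/2}(z)$ such that, in the
configuration $X\cup\{\zeta\}$, some $\psi_k$ counted in $Z_\delta(z)$ is quiet
at scale $R_{i-1}$.

If $\zeta\in A_i$ and $|\zeta'-\zeta|\le h:=\e^{-R_i}$, then $X\cup\{\zeta'\}$
belongs to $\cF_{R_{i-1}}(z)$. Indeed, the same function $\hat\psi_k$ works,
with $\zeta'$ as the exceptional point. By \eqref{move} and \eqref{cacc}, moving
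$\zeta$ adds at most $Ch\e^{\gamma R_i}\le\frac12\e^{-R_{i-1}}$ to the
$\H^{-1}$ norm of the error in \eqref{half}.

Cover $A_i$ by the cubes of a grid of side $h$, and apply Lemma~\ref{lemaverage}
to each cube that meets $A_i$. With \eqref{mecke} used in reverse, \eqref{level}
is at most
\[
\e^{CR_i}\delta w(z)^2\,\E\big\{\#(X\cap\La_{R_i}(z))\,1_{\cF_{R_{i-1}}(z)}\big\}
\le\delta w(z)^2\exp\big(CR_i-\tfrac12R_{i-1}^{1.001}\big).
\]
The sum over $i$ is at most $C\delta w(z)^2$.
\end{proof}

\subsection{The finite volume estimate}

\begin{proposition}\label{propwegner}
The estimate \eqref{wegner} holds for all $E\in[0,E_0]$, odd $L\ge3$ and
$\e^{-L}\le\delta\le1$.
\end{proposition}

\begin{proof}
By \eqref{weyl} we may assume that $L$ is large and $\delta\le E_0/2$. Take
$w(x)=\e^{-\gamma|x|}$ on cells, and $\eta=\e^{-3L}$. For $E'\in\R$, let $n(E')$
be the number of eigenvalues with $|\lambda_k|\le\eta$ of \eqref{pencil} at
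energy $E'$.

Each $\psi_k$ is centered at a cell $z$ that maximizes
$w(z)^{3/4}\norm{\chi_z\psi_k}$. This maximum is at least $c$, because
$\norm{w\psi_k}=1$ and $\sum_xw(x)^{1/2}\le C$. Thus
$\norm{\chi_zw\psi_k}^4\ge cw(z)$. By Proposition~\ref{proplocal}(b),
\beq\label{nE}
\E\,n(E')\le C\sum_zw(z)^{-1}\big(\eta w(z)^2+\e^{-4L}\big)\le C\eta
\qquad\text{for }E'\in[0,E_*].
\eeq
Let $e_k(t)$ be the ordered eigenvalues of $H_L+tw^2$. They are Lipschitz and
strictly increasing in $t$, so $n(E')=\#\{k:e_k(-\eta)\le E'\le e_k(\eta)\}$.
Since $e_k(\eta)>0$, we have $n(E')\le n(0)$ for $E'<0$. Hence \eqref{nE} holds
for all $E'\le E_*$.

Fix a smooth $f_0$ with $\chi_{[-1,1]}\le f_0\le\chi_{[-2,2]}$, and let
$f=f_0((\cdot-E)/\delta)$. Changing variables along each branch $e_k$, as in the
Birman--Solomyak formula, gives
\[
\int_{-\eta}^\eta\E\tr\big(w^2f(H_L+tw^2)\big)\di t
=\int f(E')\,\E\,n(E')\di E'\le C\eta\delta .
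\]
For $|t|\le\eta$, the operator $f(H_L+tw^2)-f(H_L)$ has norm at most
$C\eta/\delta$ and rank at most $CL^d$. Its trace norm is therefore at most
$C\delta$, and so $\E\tr(w^2f(H_L))\le C\delta$. By translation invariance on
the torus, and since $w(0)=1$, the left side is at least $L^{-d}\E\tr f(H_L)$.
\end{proof}

A function supported in $\La_L$ can be viewed on any larger torus. Taking a
torus of side about $L+4+\log(1/\delta)$, we obtain for $E\in[0,E_0]$, $L\ge1$
and $0<\delta\le1$,
\beq\label{quasi}
\P\big\{\exists\,\vphi\in\H^2_0(\La_L),\ \vphi\ne0:\
\norm{(H-E)\vphi}\le\delta\norm\vphi\big\}
\le C\big(L+\log\tfrac1\delta\big)^d\delta .
\eeq

\section{Exponential decay at a fixed energy}\label{secdecay}

Fix $E\in[0,E_0]$. A \emph{solution} in a box is an $\H^1$ function with
$(H-E)\psi=0$ there. For integers $L\ge1$ and $x\in\Z^d$, let
$\Xi_L(x)=\La_{2L+1}(x)$ and $\Gamma_L(x)=\Xi_L(x)\setminus\Xi_{L-1}(x)$. Define
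\[
a_L(x)=\sup\big\{\norm{\chi_x\psi}:\ \psi\text{ is a solution in }\Xi_L(x),\
\norm\psi_{\Gamma_L(x)}\le1\big\},
\]
and let $\beta(L)=\E\{a_L(0)^{1/4}\}$. The variable $a_L(x)$ depends only on
$X\cap\Xi_{L+1}(x)$.

Let $\chi$ be a cutoff equal to $1$ on $\Xi_{L-1}(x)$, with $\nabla\chi$
supported in the middle of $\Gamma_L(x)$. For a solution $\psi$, \eqref{cacc}
gives $\norm{(H-E)\chi\psi}\le C\norm\psi_{\Gamma_L(x)}$. So by \eqref{quasi},
for $Y\ge2$,
\beq\label{ratio}
\P\big\{\text{some solution has }\norm\psi_{\Xi_L(x)}>Y\norm\psi_{\Gamma_L(x)}\big\}
\le C(L+\log Y)^dY^{-1}.
\eeq
In particular,
\beq\label{apriori}
\E\{a_L(0)^{1/2}\}\le CL^d .
\eeq

\subsection{Sub-exponential decay}

The first step is a bootstrap in the spirit of \cite{GK1}.

\begin{lemma}\label{lemsub}
For every $\theta<1$, we have $\beta(L)\le\exp(-L^\theta)$ for all large $L$,
uniformly in $E$.
\end{lemma}

\begin{proof}
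Fix $\theta\in\,]\frac12,1[$ and $0<\epsilon<1/(8d)$. Say that a box of side $L$
is \emph{decaying} if every solution in it has norm at most $\e^{-L^\theta}$
times as large on the concentric box of side $L/2$. Let $\pi(L)$ be the
probability that this fails. By \eqref{input}, $\pi(L)\le L^{-1/2}$ for large
$L$.

Given $L$, let $\ell=L^{1/(1+\epsilon)}$, $Y=\lfloor L/(20\ell)\rfloor$, and
$l_k=L/2+5k\ell$. For $0\le k<Y$, cover the shell
$\Sigma_k=\La_{l_k+2}\setminus\La_{l_k}$ by at most $CY^{d-1}$ boxes
$\La_{\ell/2}(x)$ centered on $\partial\La_{l_k}$. Call $k$ \emph{favorable} if
all the corresponding boxes $\La_\ell(x)$ are decaying. These events are
independent for different $k$.

Suppose that the event in \eqref{quasi} does not occur for
$\delta=\e^{-\ell^\theta/2}$. If $k$ is favorable and $\psi$ is a solution in
$\La_L$, a cutoff in $\Sigma_k$ gives
\[
\norm\psi_{\La_{l_k}}\le C\e^{\ell^\theta/2}\norm\psi_{\Sigma_k}
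\le\e^{-\ell^\theta/3}\norm\psi_{\La_{l_{k+1}}}.
\]
If at least half of the $k$ are favorable, then $\La_L$ is decaying, because
$Y\ell^\theta/6\ge L^\theta$. Hence, for large $L$,
\[
\pi(L)\le2^Y\big(CY^{d-1}\pi(\ell)\big)^{Y/2}+\e^{-\ell^\theta/3}.
\]
One application gives $\pi(L)\le\exp(-L^\alpha)$ for large $L$, with some
$\alpha>0$. Each further application replaces $\alpha$ by any number less than
$\min\{\alpha+\epsilon,\theta\}/(1+\epsilon)$. In finitely many steps we reach
any $\alpha<\theta/(1+\epsilon)$.

Combine this with \eqref{ratio}, taking $Y=\exp(L^\alpha/2)$ there. Then
$a_L(0)\le\exp(-L^\alpha/2)$ outside an event of probability
$\exp(-L^\alpha/3)$. On that event use \eqref{apriori} and Cauchy--Schwarz.
Since $\alpha$ can be taken arbitrarily close to $1$, the lemma follows.
\end{proof}

\subsection{Exponential decay}

As in the fractional moment method \cite{ASFH,AENSS}, we factor the resolvent
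through two disjoint boxes and bound the middle factor conditionally on them.
Proposition~\ref{proplocal}(a) takes the place of spectral averaging. It loses a
factor $\e^{CR}$, but we can afford this because $R$ may be a smaller power of
the scale.

\begin{proposition}\label{propexp}
There is $\mu\in\,]0,1]$ such that $\beta(L)\le C\e^{-\mu L}$ for all $L\ge1$
and $E\in[0,E_0]$.
\end{proposition}

\begin{proof}
Let $\theta=0.9999$, and fix $0<\epsilon<\frac18$ with
$2(\frac12-2\epsilon)^\theta>1$. Let $L$ be large, and let $R$ be an odd integer
between $L^{0.9995}$ and $2L^{0.9995}$. Note that $R^{1.001}\ge L^{1.0004}$.
Powers of $L$ will be absorbed in $\e^{CR}$. We first prove that
\beq\label{recursion}
\beta(L)\le\e^{CR}\max_{0\le t\le\epsilon L}\e^{-\gamma t}
\beta\big(\lfloor L/2-t-R\rfloor\big)^2+\e^{-\gamma\epsilon L/2}.
\eeq

Let $G=(H_{10L+1}-E)^{-1}$. Whenever $G$ exists, the cutoff used for
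\eqref{ratio} gives
\beq\label{aG}
a_L(0)\le C\sum_{|y|=L}\norm{\chi_0G\chi_y}.
\eeq
Fix such a $y$. On the cells of the torus define
\[
t(x)=\big(L/2-\min\{|x|,|x-y|\}\big)_+,\qquad w(x)=\e^{-\gamma t(x)}.
\]
Let $\lambda$ be an eigenvalue of \eqref{pencil} of smallest modulus, with
eigenfunction $\psi$, so that $\norm{wGw}=1/|\lambda|$. For $1\le l\le L/2-R$,
apply the definition of $a_l$ in $\Xi_l(0)$ and then, to the adjoint, in
$\Xi_l(y)$. This gives
\beq\label{factor}
\norm{\chi_0G\chi_y}\le a_l(0)\,a_l(y)\,\norm{\chi_{\Gamma_l(0)}G\chi_{\Gamma_l(y)}}
\le a_l(0)\,a_l(y)\,\e^{2\gamma(L/2-l)}|\lambda|^{-1}.
\eeq
The variables $a_l(0)$ and $a_l(y)$ are independent.

On the event $|\lambda|>\e^{-2R}$ take $l=\lfloor L/2-R\rfloor$. The
contribution to $\E\norm{\chi_0G\chi_y}^{1/4}$ is at most $\e^{CR}\beta(l)^2$.

Let $\cE_z$ be the event that $|\lambda|\le\e^{-2R}$, that $z$ maximizes
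$\norm{\chi_zw\psi}$, and that $\cF_R(z)$ does not occur. On $\cE_z$ the
function $\psi$ is centered at $z$, and $\norm{\chi_zw\psi}^2\ge(10L+1)^{-d}$.
Proposition~\ref{proplocal}(a) gives, for $\delta\le\e^{-2R}$,
\beq\label{tail}
\P\big\{\cE_z,\ |\lambda|\le\delta\,\big|\,X\setminus\La_R(z)\big\}
\le\e^{CR}\delta\,\e^{-2\gamma t(z)}.
\eeq
In particular, $G$ exists almost surely on $\cE_z$, and
\[
\E\big\{|\lambda|^{-1/4}1_{\cE_z}\,\big|\,X\setminus\La_R(z)\big\}
\le\e^{CR-2\gamma t(z)}.
\]
If $t(z)\le\epsilon L$, take $l=\lfloor L/2-t(z)-R\rfloor$ in \eqref{factor}.
Then $a_l(0)$ and $a_l(y)$ depend only on $X\setminus\La_R(z)$. So $\cE_z$
contributes at most $\e^{CR-\gamma t(z)}\beta(l)^2$.

It remains to consider the event that some $\cF_R(z)$ occurs, or that, for some
$y$, an event $\cE_z$ with $t(z)>\epsilon L$ occurs. By Proposition~\ref{propF}
and \eqref{tail}, its probability is at most $\e^{CR-2\gamma\epsilon L}$. By
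\eqref{apriori} and Cauchy--Schwarz, it contributes at most
$\e^{-\gamma\epsilon L/2}$ to $\beta(L)$. Summing over $y$ and $z$ in
\eqref{aG} proves \eqref{recursion}.

Now choose $L_1$ large, and put $\mu=\min\{\gamma\epsilon/4,L_1^{\theta-1}\}$.
We claim that
\beq\label{induction}
\beta(L)\le\exp(-\mu L-L^\theta)\qquad\text{for all }L\ge L_1/4 .
\eeq
For $L\le L_1$ this follows from Lemma~\ref{lemsub}, applied with an exponent
larger than $\theta$. For $L>L_1$, the scales on the right of \eqref{recursion}
lie between $(\frac12-2\epsilon)L$ and $L/2$. By induction, and since
$2\mu\le\gamma$,
\[
\beta(L)\le\exp\big(CR-\mu L-2(\tfrac12-2\epsilon)^\theta L^\theta\big)
+\e^{-\gamma\epsilon L/2}.
\]
Here $C$ does not depend on $L_1$, and $R=o(L^\theta)$. So \eqref{induction}
holds if $L_1$ is large enough. Smaller scales are covered by \eqref{apriori}.
\end{proof}

\section{The proofs of Theorems~\ref{thm1} and \ref{thm2}}\label{secend}

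For Theorem~\ref{thm1} we use case (a) of Proposition~\ref{propinput}, and for
Theorem~\ref{thm2} case (b) with $E_*=2E_0$. The rest of the argument is the
same. The estimate \eqref{wegner} is Proposition~\ref{propwegner}. The expected
eigenvalue counting measures of $H_L$, divided by $L^d$, converge vaguely to
$\mathrm dN$ (see \cite{PF}). Hence $N$ is Lipschitz continuous on $I=[0,E_0]$.
This proves (ii).

To prove (i) we pass from a fixed energy to an interval by comparing two distant
boxes; compare \cite{ETV}. Let $L$ be large and $\delta=\e^{-\mu L/2}$. Call
$x\in\Z^d$ \emph{$E$-regular} if all $\phi\in\H^2(\Xi_L(x))$ satisfy
\beq\label{regular}
\norm{\chi_x\phi}\le\delta^{0.1}\norm\phi_{\Xi_L(x)}
+\delta^{-0.9}\norm{(H-E)\phi}_{\Xi_L(x)}.
\eeq
This property depends only on $X\cap\Xi_{L+1}(x)$, and \eqref{regular} extends
to complex $\phi$.

We claim that, for $E\in I$, regularity fails with probability at most
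$\delta^{0.8}$. We may take $x=0$. Let $G=(H_{10L+1}-E)^{-1}$. By
Propositions~\ref{propwegner} and \ref{propexp}, we have
$\norm G\le\delta^{-0.85}$ and $a_{L-1}(0)\le\delta$ outside an event of
probability $CL^d\delta^{0.85}+C\delta^{1.75}\le\delta^{0.8}$. In that case
$\norm{\chi_0G\chi_{\Gamma_L(0)}}\le a_{L-1}(0)\norm G\le\delta^{0.15}$. Now
\eqref{regular} follows from $\chi\phi=G(\chi(H-E)\phi+[H,\chi]\phi)$ and
\eqref{cacc}, with the cutoff $\chi$ of Section~\ref{secdecay}.

Given $x,y\in\Z^d$ far apart, let $L=\lfloor|x-y|/3\rfloor$. Partition $I$ into
at most $C/\delta$ intervals $J$ of length at most $\delta$, and choose
$E_J\in J$. By independence, outside an event of probability
$C\delta^{-1}\delta^{1.6}$, for every $J$ at least one of $x$ and $y$ is
$E_J$-regular. If $x$ is $E_J$-regular, apply \eqref{regular} to the images of
an orthonormal basis under $P(J)$. Since $\norm{(H-E_J)P(J)}\le\delta$, we get
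\[
\norm{\chi_xP(J)}_2\le2\delta^{0.1}\norm{\chi_{\Xi_L(x)}P(J)}_2 ,
\]
and similarly for $y$. Consider
\[
\mathcal Q=\sum_J\norm{\chi_xP(J)}_2\norm{\chi_yP(J)}_2 .
\]
By Cauchy--Schwarz and \eqref{weyl}, we always have $\mathcal Q\le C$, and
$\mathcal Q\le CL^{d/2}\delta^{0.1}$ outside the exceptional event. Therefore
$\E\mathcal Q\le C\e^{-\nu|x-y|}$ with $\nu=\mu/100$.

The random variables in \eqref{EDL} and \eqref{corr} are both bounded by
$\mathcal Q$. For the first, split $f(H)P(I)$ over the intervals $J$; for the
second, apply Cauchy--Schwarz within each $J$. When $|x-y|$ is bounded, both
estimates follow from \eqref{weyl}. This proves (i), and Theorems~\ref{thm1} and
\ref{thm2} follow. \qed

\end{document}
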